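\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\va}{{\boldsymbol a}}
\newcommand{\ve}{{\boldsymbol e}}
\newcommand{\vu}{{\boldsymbol u}}
\newcommand{\vv}{{\boldsymbol v}}
\newcommand{\vw}{{\boldsymbol w}}
\newcommand{\vx}{{\boldsymbol x}}
\newcommand{\vy}{{\boldsymbol y}}
\newcommand{\vnull}{{\boldsymbol 0}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Kd}{\mathcal{K}^d}
\newcommand{\Ko}{\mathcal{K}_0^d}
\newcommand{\Kc}{\mathcal{K}_c^d}
\newcommand{\Ud}{\mathcal{U}^d}
\newcommand{\Ld}{\mathcal{L}^d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\LE}{G}
\DeclareMathOperator{\mc}{m}
\DeclareMathOperator{\cov}{N}
\DeclareMathOperator{\cen}{c}

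\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\title[Optimality of the Minkowski--Hlawka theorem]
{The Minkowski--Hlawka theorem is asymptotically optimal for convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $o$-symmetric convex bodies in $\R^d$ of volume
$\e^{O(\sqrt{d\log d})}$ which contain a non-zero point of every lattice of
determinant one. Hence the Minkowski--Hlawka theorem admits no exponential
improvement, and the smallest lattice packing density of an $o$-symmetric
convex body is $2^{-d+o(d)}$. Without symmetry it is $4^{-d+o(d)}$. In fact,
every centered convex body can be enlarged, at a subexponential cost in volume,
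to one for which the theorem is asymptotically tight. For star bodies a volume
of $O(d^2\log d)$ suffices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

One of the oldest questions in the Geometry of Numbers asks how large a body of
given shape must be in order to contain a non-zero point of every lattice of
given determinant. Let $\Kd$ be the class of \emph{convex bodies} in $\R^d$,
i.e., of compact convex sets with non-empty interior. We write $\Kc$ for the
\emph{centered} ones, whose centroid $\cen(K)$ is the origin, and
$\Ko\subset\Kc$ for the \emph{$o$-symmetric} ones. A \emph{star body} is a set
$S=\{\vx:f(\vx)\le1\}$, where the \emph{gauge} $f$ is continuous, positively
homogeneous, and positive outside the origin. All lattices have full rank. For
a star body $S$ and a lattice $\Lambda$ let
\[
 \LE(S,\Lambda)=\#(S\cap\Lambda),\qquad
 \lambda_1(S,\Lambda)=\min\{\lambda>0:\lambda S\cap\Lambda\neq\{\vnull\}\}.
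\]
We denote by $\mc(S)$ the least constant such that
\begin{equation}\label{eq:first}
 \lambda_1(S,\Lambda)^d\vol(S)\le \mc(S)\det\Lambda
\end{equation}
for all lattices $\Lambda$. Thus $\mc(S)=\vol(S)/\Delta(S)$, where the
\emph{critical determinant} $\Delta(S)$ is the infimum of $\det\Lambda$ over
the \emph{admissible} lattices, i.e., those with $\lambda_1(S,\Lambda)\ge1$.

For convex bodies the largest values of this constant are known. Minkowski's
first theorem says that $\mc(K)\le2^d$ for $K\in\Ko$, with equality for the
cube. For $K\in\Kc$, Berg and Henk \cite{BergHenk} proved the lattice point
inequality
\[
 \LE(K,\Lambda)<2^d\left(\frac{2}{\lambda_1(K,\Lambda)}+1\right)^d,
\]
a discrete form of $\mc(K)\le4^d$, and they proposed a sharp version which
would imply Ehrhart's conjecture $\mc(K)\le(d+1)^d/d!$. The latter has recently
been proved in \cite[Chapter 8]{OAI}, and Liu \cite{Liu} showed that only
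simplices give equality.

Here we are concerned with the smallest values. The Minkowski--Hlawka theorem
\cite{Hlawka} states, in its simplest form, that every star body satisfies
\begin{equation}\label{eq:MH}
 \mc(S)\ge1.
\end{equation}
It is the basic existence theorem for lattice packings. Indeed, the density of
a densest lattice packing of $K\in\Kd$ is
\begin{equation}\label{eq:density}
 \delta_L(K)=\frac{\vol(K)}{\Delta(K-K)}
 =\mc(K-K)\,\frac{\vol(K)}{\vol(K-K)}.
\end{equation}
By Rogers and Shephard \cite{RS} we have $\vol(K-K)\le\binom{2d}{d}\vol(K)$,
with equality for simplices, and so \eqref{eq:MH} gives
\begin{equation}\label{eq:MHpacking}
 \delta_L(K)\ge2^{-d}\ \text{ for }K\in\Ko,\qquad
 \delta_L(K)\ge\binom{2d}{d}^{-1}\ \text{ for }K\in\Kd.
\end{equation}

It is a long-standing problem whether these bounds can be improved by a factor
exponential in $d$; for background we refer to \cite{Gruber,GL,Rogers}. Schmidt
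\cite{Schmidt} replaced the right-hand side of \eqref{eq:MH} by a constant
multiple of $d$. For the Euclidean unit ball $B_d$, Klartag \cite{Klartag}
obtained a constant multiple of $d^2$, see also \cite{AGZ,GGS} for subsequent
progress. For certain families, such as the $\ell_p$-balls with $p>2$,
exponential improvements do exist \cite{EOR}. In the opposite direction,
Kabatiansky and Levenshtein \cite{KL} proved $\delta_L(B_d)\le2^{-0.599d}$ for
large $d$, and this exponent was slightly improved in \cite{OAI}. As far as we
know, all previous upper bounds miss \eqref{eq:MH} and \eqref{eq:MHpacking} by
an exponential factor. For comparison, the largest lattice \emph{covering}
density of a convex body is now known to be of order $d\log d$, see
\cite{LiLiu,OAIcover1,OAIcover2}.

We show that no exponential improvement of \eqref{eq:MH} or
\eqref{eq:MHpacking} is possible. For star bodies the loss in \eqref{eq:MH} is
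even polynomial.

\begin{proposition}\label{prop:star}
For all sufficiently large $d$ there is an $o$-symmetric star body
$S\subset\R^d$, a finite union of congruent balls, such that
\[
 \mc(S)\le500\,d^2\log d.
\]
\end{proposition}

So Schmidt's theorem is within a factor $O(d\log d)$ of the truth, and no
result valid for all star bodies can exceed Klartag's bound for the ball by
more than a logarithmic factor. Our main result deals with convex bodies.

\begin{theorem}\label{thm:symmetric}
For all sufficiently large $d$ there is a $K\in\Ko$ such that every lattice
$\Lambda\subset\R^d$ satisfies
\begin{equation}\label{eq:main}
 \lambda_1(K,\Lambda)^d\vol(K)\le \e^{3\sqrt{d\log d}}\det\Lambda
\end{equation}
and
\begin{equation}\label{eq:maincount}
 \LE(K,\Lambda)\ge \e^{-3\sqrt{d\log d}}\,\frac{\vol(K)}{\det\Lambda}.
\end{equation}
In particular, $\delta_L(K)\le2^{-d}\,\e^{3\sqrt{d\log d}}$.
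\end{theorem}

By Siegel's formula \cite{Siegel}, $\vol(K)/\det\Lambda$ is the mean number of
non-zero points in $K$ of a random lattice with the determinant of $\Lambda$.
According to \eqref{eq:maincount}, no lattice at all falls exponentially below
this mean. For an arbitrary $K\in\Ko$ one can only guarantee van der Corput's
bound $2^{-d}\vol(K)/\det\Lambda$ (cf.~\cite{GL}).

We do not determine the subexponential factor in \eqref{eq:main}. In view of
Proposition \ref{prop:star} we expect the following, which would also be a
consequence of a conjecture of Venkatesh on balls (cf.~\cite{Klartag}).

\begin{conjecture}\label{conj:poly}
There is an absolute constant $c$ such that for every $d\ge2$ some $K\in\Ko$
satisfies $\mc(K)\le d^{c}$.
\end{conjecture}

The body in Theorem \ref{thm:symmetric} is an enlarged ball. Our last theorem
shows that, at the price of a larger error term, one may start from any
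centered body, for instance from the extremal bodies of Minkowski's and
Ehrhart's inequalities.

\begin{theorem}\label{thm:general}
For all sufficiently large $d$, every $C\in\Kc$ is contained in a $K\in\Kc$
such that
\[
 \frac{\vol(K)}{\vol(C)}\le \e^{d^{9/10}},\qquad
 \mc(K)\le \e^{d^{9/10}},\qquad
 \mc(K-K)\le \e^{d^{9/10}}.
\]
If $C$ is $o$-symmetric, then $K$ can be chosen $o$-symmetric.
\end{theorem}

For a centered simplex $C$, Theorem \ref{thm:general} and \eqref{eq:density}
yield
\[
 \delta_L(K)\le \e^{2d^{9/10}}\frac{\vol(C)}{\vol(C-C)}
 =\e^{2d^{9/10}}\binom{2d}{d}^{-1}.
\]
Together with Theorem \ref{thm:symmetric} and \eqref{eq:MHpacking}, this
determines the exponential order of the worst lattice packing densities.

\begin{corollary}\label{cor:packing}
As $d\to\infty$,
\[
 \inf_{K\in\Ko}\delta_L(K)=2^{-d+o(d)}\qquad\text{and}\qquad
 \inf_{K\in\Kd}\delta_L(K)=4^{-d+o(d)}.
\]
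\end{corollary}

Another consequence concerns simultaneous packing and covering. For $K\in\Ko$
let $\gamma(K)$ be the infimum of all $\gamma$ such that some packing lattice
of $K$ is a covering lattice of $\gamma K$. Butler \cite{Butler} proved that
$\gamma(K)\le2+o(1)$, uniformly in $K$. A covering has density at least one,
and so $\gamma(K)^d\delta_L(K)\ge1$. Hence Theorem \ref{thm:symmetric} shows
that Butler's constant is best possible:
\[
 \lim_{d\to\infty}\ \sup_{K\in\Ko}\gamma(K)=2.
\]

The remaining sections contain the proofs. In Section \ref{sec:star} we show
that $O(d^2\log d)$ random translates of a set meet all sufficiently dense
lattices of a universal finite family, which gives Proposition
\ref{prop:star}. The scheme of taking independent random points and a union
bound over a finite net goes back to Gluskin's work on the Banach--Mazur
distance \cite{Gluskin}; the estimate for a single lattice is Blichfeldt's
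principle \cite{Blichfeldt}. In Section \ref{sec:symmetric} we pass to the
convex hull and obtain Theorem \ref{thm:symmetric}. Theorem \ref{thm:general}
is proved in Section \ref{sec:general}, with the help of Pisier's regular
ellipsoids and Maurey's empirical method.

Throughout, $d$ is sufficiently large, logarithms are natural, $|\cdot|$ is the
Euclidean norm, and the constants in $O(\cdot)$ are absolute.

\section{The Proof of Proposition \ref{prop:star}}\label{sec:star}

If $\vol(Q)>\det\Lambda$, then by Blichfeldt's principle the difference set
$Q-Q$ contains a non-zero point of $\Lambda$. This set is the union of all
translates $Q-\vw$, $\vw\in Q$, and its volume is at least $2^d\vol(Q)$, which
accounts for the factor $2^d$ in Minkowski's theorem. We will see that very few
of these translates are needed. For a fixed lattice, a single random translate
already has a good chance.

\begin{lemma}\label{lem:blichfeldt}
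Let $Q\subset\R^d$ be compact and let $\Lambda$ be a lattice. Then the set
\[
 U=\{\vw\in Q:(Q-\vw)\cap\Lambda=\{\vnull\}\}
\]
satisfies $\vol(U)\le\det\Lambda$.
\end{lemma}

\begin{proof}
We have $U=Q\setminus\bigcup_{\vv\in\Lambda\setminus\{\vnull\}}(Q-\vv)$, so $U$
is measurable. If $\vw\in U$ and $\vv\in\Lambda\setminus\{\vnull\}$, then
$\vw+\vv\notin Q$ and thus $\vw+\vv\notin U$. Hence $U$ is mapped injectively
into $\R^d/\Lambda$, which has volume $\det\Lambda$.
\end{proof}

In order to treat all lattices at once we reduce to finitely many of them. To
this end we use the following transference theorem, in which
$\Gamma^*=\{\vy:\ip{\vy}{\vv}\in\Z\text{ for all }\vv\in\Gamma\}$ is the dual
lattice.

\begin{theorem}[Banaszczyk, \cite{Banaszczyk}]\label{thm:banaszczyk}
Let $\Gamma\subset\R^d$ be a lattice. Then every point of $\R^d$ is at distance
at most $d/(2\lambda_1(B_d,\Gamma))$ from $\Gamma^*$.
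\end{theorem}

Let $\Ud$ be the family of all finite unions of convex bodies $K$ with
$B_d\subseteq K\subseteq d^2B_d$. The gauge of such a $K$ is subadditive and
lies between $d^{-2}|\cdot|$ and $|\cdot|$. A set $S\in\Ud$ is a star body
whose gauge $f$ is the minimum of finitely many of these gauges, and so
\begin{equation}\label{eq:gauge}
 |f(\vx)-f(\vy)|\le|\vx-\vy|\qquad\text{and}\qquad f(\vx)\ge d^{-2}|\vx|
\end{equation}
for all $\vx,\vy\in\R^d$. Furthermore, let
\[
 \Ld=\{\Lambda:\Lambda\text{ is a sublattice of }d^{-6}\Z^d
 \text{ with }\det\Lambda\le3d^{2d}\}.
\]

\begin{lemma}\label{lem:net}
We have $\#\Ld\le d^{9d^2}$, and for every $S\in\Ud$ there is a
$\Lambda\in\Ld$ with
\[
 S\cap\Lambda=\{\vnull\}\qquad\text{and}\qquad\det\Lambda\le3\Delta(S).
\]
\end{lemma}

\begin{proof}
Up to scaling, $\Ld$ consists of the sublattices of $\Z^d$ of index at most
$J=3d^{8d}$. There are $\prod_ia_i^{i-1}$ Hermite normal forms with a given
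diagonal $(a_1,\dots,a_d)$ of positive integers. Therefore
\[
 \#\Ld\le\sum_{a_1\cdots a_d\le J}\ \prod_{i=1}^da_i^{d-1}
 \le J^{d+1}\Big(\sum_{a\ge1}a^{-2}\Big)^d
 \le2^d\,3^{d+1}d^{8d(d+1)}\le d^{9d^2}.
\]

Now let $S\in\Ud$ have gauge $f$. Since $B_d\subseteq S$ and since $d^2\Z^d$ is
admissible for $S$, we have $0<\Delta(S)\le d^{2d}$. Let $\Gamma$ be an
admissible lattice with $\det\Gamma\le1.05\,\Delta(S)$. Then
$\lambda_1(B_d,\Gamma)\ge1$, and Theorem \ref{thm:banaszczyk} provides vectors
$\va_i\in d^{-6}\Gamma^*$ with
\[
 \left|\va_i-\left(1+\tfrac1d\right)\ve_i\right|\le d^{-5},\qquad1\le i\le d,
\]
where $\ve_i$ is the $i$th unit vector. The matrix $A$ with rows
$\va_1,\dots,\va_d$ has the form $A=(1+\frac1d)I+E$, where $E$ has operator
norm at most $\sqrt d\,d^{-5}\le d^{-4}$. In particular, $A$ is invertible. By
the definition of the dual lattice, $\Lambda=A\Gamma$ is contained in
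$d^{-6}\Z^d$, and
\[
 \det\Lambda\le\left(1+d^{-1}+d^{-4}\right)^d\cdot1.05\,\Delta(S)\le3\Delta(S).
\]
Thus $\Lambda\in\Ld$. Finally, for $\vv\in\Gamma\setminus\{\vnull\}$ we have
$f(\vv)\ge1$, and \eqref{eq:gauge} gives
\[
 f(A\vv)\ge\left(1+d^{-1}\right)f(\vv)-d^{-4}|\vv|
 \ge\left(1+d^{-1}-d^{-2}\right)f(\vv)>1.
\]
Hence $A\vv\notin S$.
\end{proof}

For the rest of the paper we fix
\begin{equation}\label{eq:n}
 n=\lceil14\,d^2\log d\rceil.
\end{equation}
All our results rest on the next lemma.

\begin{lemma}\label{lem:key}
Let $Q\subset\R^d$ be a compact set of positive volume. Then there are
$\vw_1,\dots,\vw_n\in Q$ such that every $S\in\Ud$ containing the sets
$Q-\vw_1,\dots,Q-\vw_n$ satisfies
\[
 \Delta(S)\ge\tfrac16\vol(Q).
\]
\end{lemma}

\begin{proof}
Choose $\vw_1,\dots,\vw_n$ independently and uniformly in $Q$. Call a lattice
$\Lambda\in\Ld$ \emph{missed} if $\det\Lambda\le\frac12\vol(Q)$ and none of the
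sets $Q-\vw_j$ contains a non-zero point of $\Lambda$. By Lemma
\ref{lem:blichfeldt}, a given lattice is missed with probability at most
$2^{-n}$. Since $14\log2>9.5$, Lemma \ref{lem:net} shows that the probability
that some lattice is missed is at most
\begin{equation}\label{eq:union}
 d^{9d^2}\,2^{-n}\le d^{-d^2/2}<1.
\end{equation}
We fix points for which no lattice is missed.

Let $S\in\Ud$ contain all $Q-\vw_j$, and let $\Lambda\in\Ld$ be the lattice
assigned to $S$ by Lemma \ref{lem:net}. None of the sets $Q-\vw_j$ contains a
non-zero point of $\Lambda$, but $\Lambda$ is not missed. Consequently
$\frac12\vol(Q)<\det\Lambda\le3\Delta(S)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:star}]
Let $\vw_1,\dots,\vw_n$ be given by Lemma \ref{lem:key} for $Q=dB_d$, and let
\begin{equation}\label{eq:S}
 S=(d+1)B_d+\{\pm\vw_1,\dots,\pm\vw_n\}.
\end{equation}
This is an $o$-symmetric union of at most $2n$ balls. As $|\vw_j|\le d$, each
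of them contains $B_d$ and is contained in $(2d+1)B_d\subseteq d^2B_d$. So
$S\in\Ud$, and $S$ contains all $Q-\vw_j$. Hence
\begin{equation}\label{eq:DeltaS}
 \Delta(S)\ge\tfrac16\vol(dB_d).
\end{equation}
On the other hand, $\vol(S)\le2n(1+\frac1d)^d\vol(dB_d)\le2\e n\vol(dB_d)$, and
we conclude $\mc(S)\le12\,\e n\le500\,d^2\log d$.
\end{proof}

\section{Proof of Theorem \ref{thm:symmetric}}\label{sec:symmetric}

The convex hull of the star body \eqref{eq:S} is the sum of a ball and a
polytope. The vertices of this polytope may be almost as long as the radius of
the ball, but there are only polynomially many of them, and so its mean width
is small. Let $\sigma$ be the uniform probability measure on the unit sphere
and let $h_K(\vu)=\max_{\vx\in K}\ip{\vu}{\vx}$ be the support function of $K$.

\begin{theorem}[Urysohn, cf.~\cite{Schneider}]\label{thm:urysohn}
Let $K\in\Kd$. Then
\[
 \vol(K)\le\vol(B_d)\left(\int h_K\dd\sigma\right)^d.
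\]
\end{theorem}

The following estimate is standard, and we include its short proof.

\begin{lemma}\label{lem:width}
Let $\vw_1,\dots,\vw_n\in dB_d$ and $P=\conv\{\pm\vw_1,\dots,\pm\vw_n\}$. Then
\[
 \int h_P\dd\sigma\le\sqrt{2d\log(2n)}.
\]
\end{lemma}

\begin{proof}
The odd moments of a coordinate $u_1$ on the sphere vanish, and for $k\ge1$
\[
 \int u_1^{2k}\dd\sigma=\frac{1\cdot3\cdots(2k-1)}{d(d+2)\cdots(d+2k-2)}
 \le\frac{(2k)!}{k!\,(2d)^k}.
\]
Thus $\int\e^{s\ip{\vu}{\vw}}\dd\sigma(\vu)\le\e^{s^2|\vw|^2/(2d)}\le\e^{s^2d/2}$
for $s>0$ and $\vw\in dB_d$. By Jensen's inequality,
\[
 \exp\left(s\int h_P\dd\sigma\right)
 \le\sum_{j=1}^n\int\left(\e^{s\ip{\vu}{\vw_j}}+\e^{-s\ip{\vu}{\vw_j}}\right)
 \dd\sigma(\vu)\le2n\,\e^{s^2d/2}.
\]
The choice $s=\sqrt{2\log(2n)/d}$ gives the claim.
\end{proof}

The step from one lattice point to many is done by passing to a random
sublattice of prime index, a device familiar from proofs of the
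Minkowski--Hlawka theorem itself.

\begin{lemma}\label{lem:count}
Let $S$ be a star body and let $\Lambda$ be a lattice. Then
\[
 \LE(S,\Lambda)\ge\frac{\Delta(S)}{2\det\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $g=\LE(S,\Lambda)\ge1$. By Bertrand's postulate there is a prime $p$ with
$g<p\le2g$. No non-zero point of $S$ belongs to $p\Lambda$, since otherwise the
segment joining it to the origin would contain at least $p+1$ points of
$S\cap\Lambda$. Hence each of the $g-1$ non-zero points of $S\cap\Lambda$ lies
in the kernel of a uniformly random homomorphism $\Lambda\to\Z/p\Z$ with
probability $1/p$, and so some kernel contains none of them. This kernel is an
admissible lattice of determinant at most $p\det\Lambda$. Therefore
$\Delta(S)\le2g\det\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
Let $S$ be as in \eqref{eq:S}, let $P=\conv\{\pm\vw_1,\dots,\pm\vw_n\}$, and
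set
\[
 K=\conv S=(d+1)B_d+P\in\Ko.
\]
Since $K\supseteq S$, we get $\Delta(K)\ge\frac16\vol(dB_d)$ from
\eqref{eq:DeltaS}. We have $h_K=d+1+h_P$ on the unit sphere, so Theorem
\ref{thm:urysohn} and Lemma \ref{lem:width} yield
\[
 \frac{\vol(K)}{\vol(dB_d)}
 \le\left(1+\frac{1+\sqrt{2d\log(2n)}}{d}\right)^d
 \le\e^{1+\sqrt{2d\log(2n)}}.
\]
By \eqref{eq:n} we have $\log(2n)=(2+o(1))\log d$, and thus
\[
 \mc(K)\le6\,\e^{1+\sqrt{2d\log(2n)}}=\e^{(2+o(1))\sqrt{d\log d}}
 \le\tfrac12\,\e^{3\sqrt{d\log d}}.
\]
Now \eqref{eq:main} follows from \eqref{eq:first}, and \eqref{eq:maincount}
follows from Lemma \ref{lem:count}. Finally, $\delta_L(K)=2^{-d}\mc(K)$ by
\eqref{eq:density}.
\end{proof}

\begin{remark}
By \eqref{eq:union}, a random choice of the points $\vw_j$ produces a suitable
body $K$ with probability at least $1-d^{-d^2/2}$. Moreover, a periodic packing
by congruent copies of $K$ with $k$ copies per fundamental cell is a union of
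$k$ lattice packings, so its density is at most $k\,\delta_L(K)$. Hence such a
packing can beat $2^{-d}$ exponentially only if $k$ is exponential in $d$.
\end{remark}

The argument exploits that lattices depend on only $d^2$ parameters. It gives
no bound for arbitrary packings, nor for a body prescribed in advance, such as
the ball. The only step which loses more than a polynomial factor, and which
thus separates us from Conjecture \ref{conj:poly}, is the passage from $S$ to
$\conv S$.

\section{The Proof of Theorem \ref{thm:general}}\label{sec:general}

For general bodies we replace the mean width by covering numbers. For a compact
set $X$ and $Y\in\Kd$ let $\cov(X,Y)$ be the least number of translates of $Y$
covering $X$. We will use the evident inequalities
\[
 \cov(X,Z)\le\cov(X,Y)\cov(Y,Z),\qquad
 \cov(X+X',Y+Y')\le\cov(X,Y)\cov(X',Y'),
\]
as well as $\vol(M+X)\le\cov(X,Y)\vol(M+Y)$ for $M\in\Kd$. A suitable Euclidean
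structure is provided by Pisier's refinement of Milman's ellipsoid theorem.

\begin{theorem}[Pisier, {\cite[Chapter 7]{Pisier}}]\label{thm:pisier}
There is an absolute constant $c$ such that for every $D\in\Ko$ there is an
ellipsoid $\mathcal E\in\Ko$ with
\[
 \cov(D,t\mathcal E)\le\e^{cd/t}\quad\text{and}\quad
 \cov(\mathcal E,tD)\le\e^{cd/t}\qquad\text{for all }t\ge1.
\]
\end{theorem}

For non-symmetric bodies we also need a bound on the mixed volumes $V_j(C)$
defined by
\[
 \vol(C-\eta C)=\sum_{j=0}^d\binom dj\eta^j\,V_j(C),\qquad\eta\ge0.
\]
Note that $V_0(C)=V_d(C)=\vol(C)$.

\begin{theorem}[Artstein-Avidan, Einhorn, Florentin and Ostrover, \cite{AEFO}]
Let $C\in\Kd$ and $1\le j\le d-1$. Then
\[
 V_j(C)\le\frac{d^d}{j^j(d-j)^{d-j}}\,\vol(C).
\]
\end{theorem}

In particular, both $\binom dj$ and $V_j(C)/\vol(C)$ are at most $(\e d/j)^j$
for $1\le j\le d$. Since $(\e x/j)^j\le\e^x$ for $x\ge0$, it follows that
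\begin{equation}\label{eq:difference}
 \frac{\vol(C-\eta C)}{\vol(C)}
 \le1+\sum_{j=1}^d\left(\frac{\e d\sqrt\eta}{j}\right)^{2j}
 \le(d+1)\,\e^{2d\sqrt\eta}.
\end{equation}
From now on let
\begin{equation}\label{eq:t}
 t=\left(\frac{d}{\log d}\right)^{1/9},\qquad\text{so that}\qquad
 t^8\log d=\frac dt=o\big(d^{9/10}\big).
\end{equation}

\begin{lemma}\label{lem:polytope}
Let $A\in\Kc$ and $D\in\Ko$ with $A\subseteq D$. Then there is an $o$-symmetric
polytope $P$ such that
\[
 \Delta(A+P)\ge\e^{-O(d/t)}\vol(A)\qquad\text{and}\qquad
 \cov(P,t^{-2}D)\le\e^{O(d/t)}.
\]
\end{lemma}

\begin{proof}
The statement is invariant under invertible linear maps. By John's theorem we
may therefore assume $B_d\subseteq A\cap(-A)\subseteq\sqrt d\,B_d$. As $A$ is
centered we have $-A\subseteq dA$ (for both facts see \cite{Schneider}), and so
\begin{equation}\label{eq:john}
 B_d\subseteq A\subseteq d\,\big(A\cap(-A)\big)\subseteq d^{3/2}B_d.
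\end{equation}

Let $\mathcal E$ be the ellipsoid assigned to $D$ by Theorem \ref{thm:pisier}.
Since $A\subseteq D$, some translate of $t\mathcal E$ intersects $A$ in a set
$Q$ with $\vol(Q)\ge\e^{-cd/t}\vol(A)$. Let $\vw_1,\dots,\vw_n\in Q$ be given
by Lemma \ref{lem:key} and let $P=\conv\{\pm\vw_1,\dots,\pm\vw_n\}$. By
\eqref{eq:john} we have $B_d\subseteq A+P\subseteq2d^{3/2}B_d$, so that
$A+P\in\Ud$. This body contains all $Q-\vw_j$, whence
\[
 \Delta(A+P)\ge\tfrac16\vol(Q)\ge\tfrac16\,\e^{-cd/t}\vol(A).
\]

It remains to cover $P$. We have $P\subseteq[-\vw_1,\vw_1]+\conv W$, where
\[
 W=\{\pm(\vw_j-\vw_1):1\le j\le n\}\subseteq Q-Q\subseteq2t\mathcal E.
\]
To $\conv W$ we apply Maurey's empirical method \cite{Maurey}. Let $\|\cdot\|$
be the Hilbert norm with unit ball $\mathcal E$ and let
$k=\lceil16t^8\rceil$. A point $\vy\in\conv W$ is the mean of a probability
distribution on $W$, and independent samples $\vy_1,\dots,\vy_k$ from this
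distribution satisfy
\[
 \mathbb E\,\Big\|\vy-\frac1k\sum_{i=1}^k\vy_i\Big\|^2
 =\frac{\mathbb E\,\|\vy_1\|^2-\|\vy\|^2}{k}
 \le\frac{4t^2}{k}\le\frac1{4t^6}.
\]
So $\vy$ is within distance $\frac12t^{-3}$, in this norm, of one of the at
most $(2n)^k$ averages of $k$ points of $W$. With Theorem \ref{thm:pisier} we
obtain
\[
 \cov\big(\conv W,\tfrac12t^{-2}D\big)
 \le\cov\big(\conv W,\tfrac12t^{-3}\mathcal E\big)\,\cov(\mathcal E,tD)
 \le(2n)^k\,\e^{cd/t}.
\]
As $\vw_1\in D$, the segment $[-\vw_1,\vw_1]$ is covered by
$\lceil2t^2\rceil$ translates of $\frac12t^{-2}D$. Altogether, by \eqref{eq:n}
and \eqref{eq:t},
\[
 \cov(P,t^{-2}D)\le\lceil2t^2\rceil\,(2n)^k\,\e^{cd/t}=\e^{O(d/t)}.\qedhere
\]
\end{proof}

Adding an $o$-symmetric polytope may move the centroid. This can be corrected
by adding a segment.

\begin{lemma}\label{lem:centering}
Let $L\in\Kd$ with $\vnull\in L$. Then there is a $K\in\Kc$ with
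$L\subseteq K$,
\[
 \vol(K)\le(2d+1)\vol(L)\quad\text{and}\quad\vol(K-K)\le(4d+1)\vol(L-L).
\]
\end{lemma}

\begin{proof}
For $\vx\ne\vnull$, every chord of $L+[-\vx,\vx]$ parallel to $\vx$ has the
same midpoint as the chord of $L$ on the same line. By Fubini's theorem the
centroid of $L+[-\vx,\vx]$ is an average of these midpoints, and hence it lies
in $L$. Thus $\vx\mapsto\cen(L+[-\vx,\vx])$ is a continuous map from $L$ to
itself, and by Brouwer's theorem it has a fixed point $\vx\in L$. The body
\[
 K=L+[-\vx,\vx]-\vx=L+[-2\vx,\vnull]
\]
is centered and contains $L$, and $K-K=(L-L)+[-2\vx,2\vx]$.

Let $M$ be a convex body containing $[\vnull,\vx]$. For $s\ge0$ the volume of
$M+s[\vnull,\vx]$ is an affine function of $s$, and it is at most
$(1+s)^d\vol(M)$, with equality at $s=0$. Comparing the derivatives at $s=0$
gives
\[
 \vol(M+s[\vnull,\vx])\le(1+sd)\vol(M),\qquad s\ge0.
\]
We apply this to $M=L$ with $s=2$ and to $M=L-L$ with $s=4$.
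\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $C\in\Kc$ and $D=C-C$, so that $C\subseteq D$. Let $P_1$ and $P_2$ be the
polytopes given by Lemma \ref{lem:polytope} for $A=C$ and $A=D$, respectively.
We set $P=P_1+P_2$, $\eta=2t^{-2}$ and $L=C+P$. Then $L\supseteq C+P_1$ and
$L-L=D+2P\supseteq D+P_2$, and therefore
\begin{equation}\label{eq:lower}
 \Delta(L)\ge\e^{-O(d/t)}\vol(C),\qquad
 \Delta(L-L)\ge\e^{-O(d/t)}\vol(D).
\end{equation}
Moreover, $\cov(P,\eta D)\le\e^{O(d/t)}$. Since $\vnull\in C$, we have
\[
 C+\eta D=(1+\eta)C-\eta C\subseteq(1+\eta)(C-\eta C).
\]
Using \eqref{eq:difference} and $d\sqrt\eta=O(d/t)$ we find
\begin{equation}\label{eq:upper}
\begin{split}
 \vol(L)&\le\cov(P,\eta D)\,(1+\eta)^d\vol(C-\eta C)\le\e^{O(d/t)}\vol(C),\\
 \vol(L-L)&\le\cov(P,\eta D)\,(1+2\eta)^d\vol(D)\le\e^{O(d/t)}\vol(D).
\end{split}
\end{equation}

If $C$ is $o$-symmetric, then so is $L$, and we take $K=L$. Otherwise let $K$
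be given by Lemma \ref{lem:centering}. In both cases $K\in\Kc$ and
$C\subseteq L\subseteq K$. The bounds \eqref{eq:lower} remain valid for $K$
because $\Delta$ is monotone, and the bounds \eqref{eq:upper} remain valid by
Lemma \ref{lem:centering}. Hence each of the three quantities
\[
 \frac{\vol(K)}{\vol(C)},\qquad\mc(K)=\frac{\vol(K)}{\Delta(K)},\qquad
 \mc(K-K)=\frac{\vol(K-K)}{\Delta(K-K)}
\]
is at most $\e^{O(d/t)}$. By \eqref{eq:t} this is at most $\e^{d^{9/10}}$ once
$d$ exceeds an absolute constant.
\end{proof}

\end{document}
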